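\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ul}{\underline}
\newcommand{\dd}{\mathrm d_h}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\sY}{\mathsf Y}

\begin{document}
\title[Convex obstacles in arbitrary position]{Resonance gap and Strichartz estimates without loss outside convex obstacles in arbitrary position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finitely many disjoint strictly convex obstacles in $\R^d$. Assuming only Ikawa's pressure condition, we obtain a resonance-free strip, the resolvent estimate with logarithmic loss and, for $d\ge3$, global Strichartz estimates without loss for the Schr\"odinger and wave equations. The no-shadow (no-eclipse) condition is removed entirely: trapped rays may be tangent to the obstacles infinitely many times.
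\end{abstract}
\maketitle

\section{Introduction}

Let $\Theta_1,\dots,\Theta_N$ be disjoint compact convex subsets of $\R^d$, with smooth boundaries and positive principal curvatures. Let $\Omega$ be the complement of their union and $\Delta$ the Dirichlet Laplacian on $\Omega$. We consider the equations
\begin{align}
&i\partial_tu+\Delta u=0,&& u(0)=u_0,\label{schr}\\
&\partial_t^2u-\Delta u=0,&& (u,\partial_tu)(0)=(u_0,u_1),\label{wave}
\end{align}
and the outgoing resolvent $R(\lambda)$, which equals $(-\Delta-\lambda^2)^{-1}$ for $\Im\lambda>0$. The question is whether solutions disperse as well as they do in free space.

The Euclidean Strichartz estimates \cite{Str,GV,KT} hold outside one obstacle, away from the endpoint \cite{SS95,SS00,Bur03,Met,Iva}. When $N\ge2$ there are trapped rays, and the local smoothing effect has a loss \cite{Bur04}. Burq, Guillarmou and Hassell \cite{BGH} discovered that, on manifolds without boundary, sufficiently unstable trapping causes no loss in the Strichartz estimates; see \cite{HSTZ} for recent progress. Lafontaine proved the same outside two obstacles \cite{Laf17a,Laf17b}, and then outside several obstacles in $\R^3$ \cite{Laf18}. Such estimates are an input of the nonlinear scattering theory of \cite{LL}.

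For $N\ge3$ the theory rests on two assumptions of Ikawa \cite{Ika}. The first says that the instability of the trapped rays outweighs their number. The second says that no obstacle is in shadow:
\begin{equation}\label{shadow}
\operatorname{Conv}(\Theta_i\cup\Theta_j)\cap\Theta_k=\emptyset\quad\text{for distinct }i,j,k.
\end{equation}
Under these assumptions Ikawa obtained a resonance-free strip, and Burq \cite{Bur04} a resolvent bound with logarithmic loss. Condition \eqref{shadow} is also assumed in \cite{PS,NSZ,Laf18}, and in the work of Vacossin \cite{Vac}, who removed the first assumption in the plane.

The role of \eqref{shadow} is to keep trapped rays away from tangency. Without it the billiard map has square root singularities on the trapped set, and a trapped wave can be diffracted at every passage. Lafontaine \cite{Laf18} suggested that \eqref{shadow} may be technical, but left open, with some doubt, the case of a tangent trapped ray. Repeated tangencies are also the difficulty left open by the recent trace formula of \cite{Kan}. We show that \eqref{shadow} can be dropped in all cases.

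Let $\mathcal L$ be the manifold of oriented lines, with a fixed Riemannian metric, and let $\beta_j$ be the reflection of lines on $\Theta_j$. A \emph{story} is a sequence $J=(j_1,\dots,j_k)$ with $j_i\ne j_{i+1}$. A \emph{ray with story $J$} is a broken line reflected transversally on $\Theta_{j_1},\dots,\Theta_{j_k}$, whose segments between consecutive reflections lie in $\overline\Omega$. These segments may be tangent to other obstacles. If $A$ is the differential of $\beta_J=\beta_{j_k}\circ\dots\circ\beta_{j_1}$ along such a ray $\gamma$, we set $\Lambda(\gamma)=\det(1+A^*A)^{1/2}$. This is comparable to the product of the $d-1$ largest singular values of $A$.

\begin{defn}[Pressure condition]
There are $C,c>0$ such that
\begin{equation}\label{P}
Z_k:=\sum_{|J|=k}\ \sup_{\gamma\text{ with story }J}\Lambda(\gamma)^{-1/2}\le Ce^{-ck}\quad\text{for all }k.
\end{equation}
Stories that no ray follows contribute zero.
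\end{defn}

Under \eqref{shadow}, this is the usual pressure form of Ikawa's first assumption, see \cite{NZ}. For an example, let $d\ge3$, let the curvatures be at least $\kappa_0$ and the mutual distances at least $\ell$. A convex front reflected at an angle of cosine $c$ then expands during the next flight by at least $(1+2\kappa_0\ell/c)(1+2\kappa_0\ell c)\ge(1+2\kappa_0\ell)^2$. Hence \eqref{P} holds if $2\kappa_0\ell>N-2$, whatever the positions of the obstacles.

\begin{thm}\label{th1}
Let $d\ge2$ and assume \eqref{P}. There are $\alpha_0,\lambda_0>0$ such that, for every $\chi\in C_c^\infty(\R^d)$, the operator $\chi R(\lambda)\chi$ is holomorphic in $\{\Re\lambda\ge\lambda_0,\ |\Im\lambda|\le\alpha_0\}$ and bounded there by $C|\lambda|^C$ on $L^2(\Omega)$. Moreover
\[
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C\,\frac{\log\lambda}{\lambda},\qquad\lambda\ge\lambda_0 .
\]
\end{thm}

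In odd dimensions this gives, by the usual contour deformation \cite{Ika,DZ}, exponential decay of the local energy with a finite loss of derivatives. In the next statement, $\dot H^s$ is defined by the spectral theorem for $-\Delta$.

\begin{thm}\label{th2}
Let $d\ge3$, assume \eqref{P}, and let $2<q\le\infty$ and $2\le r<\infty$. If $\frac2q+\frac dr=\frac d2$, the solutions of \eqref{schr} satisfy
\[
\|u\|_{L^q(\R,L^r(\Omega))}\lesssim\|u_0\|_{L^2}.
\]
If $\frac2q+\frac{d-1}r\le\frac{d-1}2$ and $\frac1q+\frac dr=\frac d2-s$, the solutions of \eqref{wave} satisfy
\[
\|u\|_{L^q(\R,L^r(\Omega))}\lesssim\|u_0\|_{\dot H^s}+\|u_1\|_{\dot H^{s-1}}.
\]
\end{thm}

We do not remove the pressure condition, and we do not treat the endpoint $q=2$. Nor do we claim that $\alpha_0$ is given by the pressure, or that \eqref{P} can be tested on periodic rays alone when there are shadows.

\subsection*{Overview of the proof}
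We reduce the problem to the powers of an operator $M$ that describes one reflection. No attempt is made to compute a wave that has been diffracted many times.

We first bound the absolute values of wave packet coefficients. Two rays with the same story separate monotonically, up to tangency and slightly beyond. This gives a norm $\cB$ in which the passage of a shadow boundary is a \emph{bounded} operator and an almost tangent reflection is a \emph{small} one. Boundedness is not enough, since a constant lost at each shadow boundary would defeat \eqref{P}.

We therefore give each obstacle a thin boundary layer with a complex transparency $v$. For $v=1$ the layer is transparent, there is no diffraction, and \eqref{P} makes the evolution contract in $\cB$. The same is then true for $v$ near $1$. For $|v|\le1$ the layer creates no energy, so the evolution is bounded in $L^2$. Complex interpolation now gives a contraction for the opaque layer $v=0$, in a space between $L^2$ and $\cB$. The almost tangent reflections are put back as a small perturbation.

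Several ingredients have known sources. The monotone quantity is a finite difference version of the quadratic form of dispersing billiards \cite{Woj}. The estimate for $v=1$ is a hyperbolic dispersion estimate, as in \cite{Ika,Ana,NZ}. The norm $\cB$ is modelled on those of \cite{DL}, and interpolation of anisotropic spaces was used for discontinuous maps in \cite{BG}. The description of one tangency is that of Melrose and Taylor \cite{MT85,MT87}. We have not seen the interpolation in $v$ elsewhere.

\subsection*{Notations}
\begin{itemize}
\item $n=d-1$. A line is written $z=(\omega,y)$, with $\omega\in\mathbb S^n$ and $y\perp\omega$. Thus $\mathcal L\simeq T^*\mathbb S^n$.
\item $\nu(p)$ is the unit normal at $p\in\partial\Theta_j$ pointing into $\Omega$.
\item When two objects $a,a'$ are compared, $\ul a=a-a'$.
\item The frequency satisfies $\Re\lambda\in I=[1/(4h),4/h]$. Pseudodifferential and Fourier integral operators have semiclassical parameter $1/\lambda$.
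\item $\dd(z,\Gamma)=1+h^{-1/2}\dist(z,\Gamma)$.
\item Three parameters $\delta\ll1$, $K_0\gg1$ and $h\ll1$ are chosen in this order. Estimates hold when $K_0$ is large and $h$ is small, depending on $\delta$ and on the other fixed quantities. Until the end of Section~\ref{sec:decay}, the constants $C,C_L,\dots$ do not depend on these three parameters.
\end{itemize}

\section{Monotonicity of the billiard flow}

Fix $\rho>0$ such that the $2\rho$-neighborhoods of the obstacles are disjoint, and write $\Theta_j^\rho$ for the $\rho$-neighborhood. Let $\cU_j$ be the set of lines meeting $\Theta_j^{\rho/2}$. Such a line enters $\Theta_j^\rho$ at a point $x_j^-(z)$ and leaves it at a point $x_j^+(z)$, and both depend smoothly on $z$. For two lines of $\cU_j$ we set
\[
Q_j^\pm(z,z')=\big(x_j^\pm(z)-x_j^\pm(z')\big)\cdot(\omega-\omega').
\]
Moving the base points forward increases this quantity, because
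\begin{equation}\label{flight}
(x+t\omega-x'-t'\omega')\cdot\ul\omega=\ul x\cdot\ul\omega+\tfrac12(t+t')|\ul\omega|^2 .
\end{equation}

Let $\cD_j$ be the diagonal of $\cU_j\times\cU_j$. For $\vartheta\ge0$, let $\cR_j^\vartheta$ be the set of pairs $(z^-,z^+)$ of lines through a point $p\in\partial\Theta_j$ such that
\[
\omega^+=\omega^-+2c\,\nu(p),\qquad c:=-\omega^-\cdot\nu(p)\ge-\vartheta .
\]
We call $c$ the incidence. True reflections have $c\ge0$. Slightly negative values will describe diffraction into the shadow.

\begin{lem}\label{lem:refl}
There is $\kappa>0$ such that, for $\vartheta$ small, $\cR_j^\vartheta$ is a smooth manifold with boundary, and any two of its elements satisfy
\begin{gather}
|\ul p|+|\ul z^\pm|\le C\big(|\ul z^\mp|+|\ul\omega^\pm|\big),\label{lip}\\
\ul p\cdot\ul\omega^+-\ul p\cdot\ul\omega^-\ge\big(2\kappa\max(c,0)-C\vartheta\big)|\ul p|^2 .\label{gain}
\end{gather}
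\end{lem}

\begin{proof}
The map $(p,\omega^-)\mapsto(z^-,\omega^+)$ is injective on the compact set $\{c\ge0\}$, since $p$ is the first point of $z^-$ in $\Theta_j$. It is also an immersion there. This is clear if $c>0$. If $c=0$, the kernel of $dz^-$ consists of the motions of $p$ in the direction $\omega^-$, and these change $\omega^+$ to first order because the curvature is positive. So the map is a bi-Lipschitz embedding on $\{c\ge-\vartheta\}$ for small $\vartheta$. Together with time reversal this gives \eqref{lip}.

The left side of \eqref{gain} is $2c\,\ul p\cdot\nu(p)-2c'\,\ul p\cdot\nu(p')$. By strict convexity, both $\ul p\cdot\nu(p)$ and $-\ul p\cdot\nu(p')$ lie between $\kappa|\ul p|^2$ and $C|\ul p|^2$.
\end{proof}

A \emph{link} from $i$ to $j\ne i$ is a pair $(z^-,z^+)\in\cD_i\cup\cR_i^\vartheta$ such that $z^+\in\cU_j$ and $z^+$ meets $\Theta_i^\rho$ before $\Theta_j^\rho$. The other obstacles are ignored. An \emph{$\varepsilon$-chain} of length $l$ is a sequence of lines $z_i\in\cU_{j_i}$, $0\le i\le l$, such that each $(z_i,z_{i+1})$ is within $\varepsilon$ of a link from $j_i$ to $j_{i+1}$. Its \emph{type} is the sequence $(j_i)$ together with the choice between $\cD$ and $\cR$ at each step.

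\begin{prop}\label{prop:chain}
There is $l_0$ with the following property. If $l\ge l_0$ and $\vartheta$ is small depending on $l$, then two $\varepsilon$-chains of length $l$ and of the same type satisfy
\begin{equation}\label{chain}
Q^-_{j_l}(z_l,z_l')-Q^-_{j_0}(z_0,z_0')\ge c_l\sum_{i=0}^l|\ul z_i|^2-C_l\varepsilon^2 .
\end{equation}
If $\varepsilon=\vartheta=0$, the left side is at least $c(|\ul z_0|^2+|\ul z_l|^2)$, with $c>0$ independent of $l\ge l_0$.
\end{prop}

\begin{proof}
By \eqref{flight} and \eqref{gain}, the increment of $Q^-$ along two links of the same type is at least
\begin{equation}\label{incr}
\tfrac\rho2\big(|\ul\omega^-|^2+|\ul\omega^+|^2\big)+\big(2\kappa\max(c,0)-C\vartheta\big)|\ul p|^2,
\end{equation}
where $\ul p=0$ and $c=0$ for diagonal links.

Each link advances the entry point by at least $\rho$. Choose $l_0$ so that $l_0\rho$ is much larger than the diameter of $\bigcup\Theta_j^\rho$. A chain of length $l_0$ cannot then be almost straight. So there is $c_0>0$ such that, if $\varepsilon,\vartheta\le c_0$, one of its incidences is at least $c_0$. For $\varepsilon>c_0$, \eqref{chain} is trivial.

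The sum of the terms \eqref{incr} thus controls all the $|\ul\omega_i|^2$ and one of the $|\ul p_i|^2$. Starting from that reflection and applying \eqref{lip} in both directions, we see that it controls all the $|\ul z_i|^2$ and $|\ul p_i|^2$, up to $C\varepsilon^2$. The terms $C\vartheta|\ul p_i|^2$ are absorbed. Moving two lines by $\varepsilon$ changes $Q^-$ by at most $C\varepsilon(|\ul z|+\varepsilon)$, which is absorbed as well. This proves \eqref{chain}.

If $\varepsilon=\vartheta=0$, all the increments are nonnegative. We apply \eqref{chain} to the first $l_0$ links, and then to the last $l_0$ links.
\end{proof}

Define $Z_k^\delta$ as in \eqref{P}, but allow the segments between reflections to penetrate the other obstacles to depth $\delta$.

\begin{lem}\label{lem:Z}
For fixed $k$, $\limsup_{\delta\to0}Z_k^\delta\le Z_k$.
\end{lem}

\begin{proof}
Consider rays with story $J$, with $\delta\to0$ and $\Lambda$ bounded. Then $d\beta_J$ is bounded. Apply \eqref{incr} to an infinitesimal variation of the ray. We get $\sum|\dot\omega_i|^2\le C(|\dot z_0|^2+|\dot z_k|^2)\le C|\dot z_0|^2$, and then $|\dot p_i|+|\dot z_i|\le C|\dot z_0|$ by \eqref{lip}. The maps $\dot z_0\mapsto\dot z_i$ are symplectic, so their inverses are bounded too.

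The motion of each reflection point is therefore bounded by that of the incoming line. At incidence $c$, a normal translation of the line moves this point at speed comparable to $1/c$. So the incidences are bounded below. A subsequence converges to a ray with story $J$, and $\Lambda$ converges along it.
\end{proof}

\section{Scattering by one obstacle}

In this section $\Theta$ is one of the obstacles, and we drop its index. From now on $\vartheta=h^{1/6}$ and $\cR=\cR^\vartheta$.

\subsection{Wave packets}
Take volume preserving charts $\xi$ on $\mathbb S^n$, a partition of unity $\sum\chi_\alpha^2=1$, and a real $g\in C_c^\infty(\R^n)$ with $\sum_{k\in\mathbb Z^n}g(\cdot-k)^2=1$. For a small constant $\epsilon$ and a suitable $c_\lambda\simeq1$, the functions
\[
c_\lambda h^{-n/4}\chi_\alpha(\xi)\,g\Big(\frac{\xi-\xi_0}{\sqrt h}\Big)e^{-i\lambda y\cdot\xi},\qquad \xi_0\in\sqrt h\,\mathbb Z^n,\quad y\in\epsilon\sqrt h\,\mathbb Z^n,
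\]
form a Parseval frame of $L^2(\mathbb S^n)$ for every $\lambda\in I$, by Fourier series. We denote them by $\phi_z$, where $z$ is the line corresponding to $(\xi_0,y)$. A ball of radius $K\sqrt h$, $K\ge1$, contains $O(K^{2n})$ indices. We use the same construction on $\R^n$.

For the Schr\"odinger equation we must also follow the dependence on $\lambda$. For functions on $I$, set
\[
\|f\|_X=\inf\Big\{\sum_i\sum_{l\le2}\frac{\sup_I|\partial_\lambda^lf_i|}{l!\,(K_0\sqrt h)^{l}}\ :\ f=\sum_ie^{i\lambda s_i}f_i,\ s_i\in\R\Big\}.
\]
This defines a Banach algebra $X\subset L^\infty(I)$, a variant of Sj\"ostrand's algebra \cite{Sj}. An operator $Z(\lambda)$ has \emph{size $\mathsf a$ along} a relation $\mathcal C$ if, for every $L$,
\[
\|\langle Z\phi_z,\phi_{z'}\rangle\|_X\le C_L\,\mathsf a\;\dd\big((z,z'),\mathcal C\big)^{-L}.
\]

By non-stationary phase, a compactly microlocalized Fourier integral operator has bounded size along its canonical graph. Composing with it transports relations and preserves sizes up to a constant.

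Here and below, the bounds in $X$ are proved in the same way as the pointwise bounds. Indeed, each matrix element is a finite sum of integrals with a phase $\lambda\Phi$, where $\Phi$ is Lipschitz, concentrated on a set of diameter $O(\sqrt h)$. If $s$ is a value of $\Phi$ on that set, applying $\partial_\lambda-is$ inserts a factor $O(\sqrt h)$, which is absorbed in the window. In particular, the derivative terms in the norm are $O(K_0^{-1})$.

\begin{lem}\label{lem:fio}
Let $Z$ be a compactly microlocalized Fourier integral operator associated with a canonical transformation $\beta$, with principal symbol of modulus at most $1$. Suppose that $\det(1+d\beta^*d\beta)^{1/2}\ge\Lambda$ on its microsupport. Then $Z$ has size $\Lambda^{-1/2}$ along the graph of $\beta$, with constants $C_L$ independent of $Z$, once $K_0$ is large and $h$ is small depending on $Z$ and $L$.
\end{lem}

\begin{proof}
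The bound holds with constants that depend on $Z$. Taking $K_0$ large disposes of the derivatives in $\lambda$. Using the exponent $L+1$ disposes of the pairs with $\dd\ge K$, for some $K=K(Z,L)$.

For the other pairs, rescale by $\sqrt h$. Up to $o(1)$, the matrix element is the principal symbol times a matrix coefficient of the metaplectic operator of $A=d\beta$. This coefficient is taken between translates, by $u$ and $u'$, of two windows in a bounded subset of the Schwartz space. For standard Gaussian windows its modulus is
\[
C\det(1+A^*A)^{-1/4}\exp\big(-c\dist((u,u'),\operatorname{graph}A)^2\big);
\]
see also \cite{CNT}. Expanding the windows in translated Gaussians gives the claim.
\end{proof}

\subsection{The scattering matrix}
Let $R_0$ be the free resolvent and $R_\Theta$ the Dirichlet resolvent outside $\Theta$. Set
\[
Hf(x)=\Big(\frac\lambda{2\pi}\Big)^{n/2}\int_{\mathbb S^n}e^{i\lambda x\cdot\omega}f(\omega)\,d\omega .
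\]
The \emph{far field} of $R_0g$ is $g^\infty=\frac i{2\lambda}H^*g$, where $H^*$ is continued holomorphically from real $\lambda$. Any outgoing solution outside $\Theta$ has a far field, obtained by cutting it off near $\Theta$.

Suppose that a hyperplane separates $\operatorname{supp}g$ from a compact set $V$. Let $\chi\in C^\infty(\mathbb S^n)$ equal $1$ near the directions from $\operatorname{supp}g$ to $V$, and $0$ near the opposite directions. Stationary phase in the identity $R_0(\lambda)-R_0(-\lambda)=\frac i{2\lambda}HH^*$ gives
\begin{equation}\label{far}
R_0g=H\chi g^\infty+O(h^\infty)\|g\|\quad\text{on }V.
\end{equation}

Let $Ef$ be the outgoing solution outside $\Theta$ that equals $-Hf$ on $\partial\Theta$, and let $Tf$ be its far field. Then $H_\Theta=H+E$ is the total field, and $S=1+T$ is the scattering matrix, which is unitary for real $\lambda$. Let $Fg$ be the far field of $(R_\Theta-R_0)g$. By the symmetry of the Green function,
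\begin{equation}\label{recip}
Fg(\omega)=\tfrac i{2\lambda}({}^tEg)(-\omega).
\end{equation}

We use two standard facts.
\begin{itemize}
\item The obstacle is non-trapping. So, for every $A$, the cut-off resolvent $R_\Theta$ is holomorphic in $|\Im\lambda|\le A\log(1/h)$ and bounded by $C_Ahe^{C|\Im\lambda|}$, with $C$ independent of $A$ \cite[\S4.6]{DZ}. Hence $T$, and locally $E$ and $\lambda F$, are $O(e^{C|\Im\lambda|})$ there.
\item Singularities propagate along reflected and tangent rays \cite{MS}. Microlocally, $S=1$ near the lines that miss $\Theta$. Near the lines that hit it transversally, geometrical optics shows that $S$ is a Fourier integral operator associated with $\beta$.
\end{itemize}

Let now $z_0=(\omega_0,\cdot)$ be tangent to $\Theta$ at $x_0$. Put $A_\pm(t)=e^{\mp i\pi/3}\Ai(e^{\pm2\pi i/3}t)$ and $m=-A_-/A_+$. Then $A_++A_-=\Ai$ and $|m|=1$. As $t\to+\infty$, $m-1$ is rapidly decreasing. As $t\to-\infty$, $A_\pm$ is $e^{\pm\frac23i|t|^{3/2}}$ times an elliptic classical symbol of order $-1/4$.

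We recall the parametrix of Melrose and Taylor \cite{MT85,MT87,Zw}; see also \cite{SS95} and \cite[\S2.2]{Iva}. There are smooth real functions $\theta,\zeta$ and classical symbols $a,b$ of order zero, defined for $x$ near $x_0$ and $\eta=(\eta_1,\eta')\in\R^n$ near $0$, with the following properties. On $\partial\Theta$,
\[
\zeta=\eta_1,\qquad\partial_\nu\zeta<0,\qquad a\ne0,\qquad b=0 .
\]
Moreover $\nabla_x\theta(x_0,0)=\omega_0$, and the mixed Hessian of $\theta|_{\partial\Theta}$ is invertible. The eikonal and transport equations hold in $\zeta\le0$, and to infinite order at $\partial\Theta$. Consequently, with $t=\lambda^{2/3}\zeta$ and $t_0=\lambda^{2/3}\eta_1$, the function
\begin{equation}\label{MT}
\begin{gathered}
u[f]=\lambda^{\frac n2+\frac16}\int e^{i\lambda\theta}\big(a\mathcal A(t)+i\lambda^{-1/3}b\mathcal A'(t)\big)f(\eta)\,d\eta,\\
\mathcal A=A_-+m(t_0)A_+,
\end{gathered}
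\end{equation}
vanishes on $\partial\Theta$ and solves the Helmholtz equation near $x_0$ up to $O(h^\infty)$. We also write $m$ for the multiplication by $m(t_0)$.

\begin{prop}\label{prop:nf}
There are elliptic Fourier integral operators $G,\tilde G$, mapping a neighborhood of $(y_0,0)$, $y_0=\partial_\eta\theta(x_0,0)$, to a neighborhood of $z_0$, such that microlocally
\[
H_\Theta Gf=u[f]\ \text{ near }x_0,\qquad SG=\tilde Gm .
\]
The lines that miss $\Theta$ correspond to $\eta_1>0$, and $G=\tilde G$ microlocally there.
\end{prop}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ near $x_0$, and let $f$ be microlocalized close to $(y_0,0)$. By non-stationary phase, $(-\Delta-\lambda^2)(\chi u[f])=g_-+g_++O(h^\infty)$. Here $g_-$ and $g_+$ are microlocalized near the parts of $z_0$ in $\operatorname{supp}\nabla\chi$ before and after $x_0$.

On these parts $\zeta<0$, and only the term $A_-$, respectively $A_+$, contributes. These terms are Fourier integral operators with phases $\theta\mp\frac23|\zeta|^{3/2}$, applied to $f$ and $mf$, and they are free solutions. We define $G$ and $\tilde G$ by writing them as $HGf$ and $H\tilde Gmf$. Then $g_-^\infty=Gf$ and $g_+^\infty=-\tilde Gmf$.

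Near $\Theta$, $R_0g_+$ is negligible, and $R_0g_-=HGf$ by \eqref{far}. Hence
\[
\chi u[f]=R_\Theta(g_-+g_+)=R_0g_++R_0g_-+EGf+O(h^\infty).
\]
Restricting near $x_0$ gives the first identity. Taking far fields gives the second.

For $\eta_1<0$, the rays of the phase $\theta-\frac23|\zeta|^{3/2}$ reach $\partial\Theta$ transversally. For $\eta_1>0$ we have $m=1+O(h^\infty)$, and $u[f]$ is a free solution that is negligible near $\partial\Theta$. So these lines miss $\Theta$, $S=1$ there, and $G=\tilde G$.
\end{proof}

\subsection{Cutting the scattering matrix}
Fix a smooth $\sigma_0$ with values in $[0,1]$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Set $\sigma=\sigma_0(\eta_1/(\delta\sqrt h))$. For two points $(y,\eta)$ and $(\tilde y,\tilde\eta)$ write $s=y_1-\tilde y_1$. Let $\mathcal M$ be the relation defined by $\eta=\tilde\eta$, $y'=\tilde y'$ and
\[
\big(\eta_1\ge0,\ s=0\big)\quad\text{or}\quad\big(\eta_1=-s^2/4,\ s\ge-h^{1/5}\big).
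\]

\begin{lem}\label{lem:mult}
The multipliers $m$ and $\sigma$ have size $1$ along $\mathcal M$. The multiplier $m-\sigma$, smoothly cut off to $\eta_1\ge-C\delta$, has size $\delta^{1/8}$.
\end{lem}

\begin{proof}
A matrix element vanishes unless $|\eta-\tilde\eta|\le C\sqrt h$, and it decays rapidly in $|y'-\tilde y'|/\sqrt h$. It remains to consider
\[
h^{-1/2}\int g_1\Big(\frac{e-\eta_1}{\sqrt h}\Big)f(e)e^{-i\lambda se}\,de,
\]
where $g_1\in C_c^\infty$ and $f$ is the multiplier. This integral is bounded. Let $K\sqrt h$ be the distance from $(\eta_1,s)$ to the two curves defining $\mathcal M$, with $K$ large.

If $\eta_1\ge C\sqrt h$, then $f=1+O(h^\infty)$ on the window, and the decay is clear.

If $|\eta_1|\le C\sqrt h$, then $f^{(l)}=O(h^{-3l/4})$ on the window. Each integration by parts gains $h^{1/4}/|s|$. Either $s\le-h^{1/5}$ and the integral is $O(h^\infty)$, or $K\le Cs^2/\sqrt h$. Both cases are acceptable.

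If $\eta_1\le-C\sqrt h$, then $\sigma=0$. For $m$, the phase has first derivative $2|e|^{1/2}-s$ and second derivative of size $\mathsf b=|\eta_1|^{-1/2}\le h^{-1/4}$. If $s\le-h^{1/5}$, the integral is again $O(h^\infty)$. Otherwise the definition of $K$ gives $\big|2|e|^{1/2}-s\big|\ge cK^{1/2}\mathsf b\sqrt h$ on the window. Each integration by parts then gains $K^{-1/2}$.

For $m-\sigma$, the region $e\ge\delta\sqrt h$ is negligible, and the region $|e|\le\delta\sqrt h$ contributes $O(\delta)$. On $[-C\delta,-\delta\sqrt h]$ the second derivative of the phase is at least $c\delta^{-1/2}$, so van der Corput's lemma gives $O(\delta^{1/4})$. We take the geometric mean of this bound and the decay already proved.
\end{proof}

The canonical maps of $G$ and $\tilde G$ send the first part of $\mathcal M$ into $\cD$. They send the half $s>0$ of the second part onto the graph of $\beta$. Two smooth manifolds that share a half agree to infinite order along its edge. So the image of $\mathcal M$ lies within $O(h^\infty)$ of $\cD\cup\cR$. For the same reason the phases and symbols of $G$ and $\tilde G$ agree to infinite order at $\eta_1=0$, and $(\tilde G-G)\sigma=O(h^\infty)$.

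Let $w(z)$ be the minimum along $z$ of the signed distance to $\Theta$. It is a smooth defining function of the set of tangent lines. Near that set, $w$ and $w\circ\beta$ are comparable on $\{w<0\}$. Fix $b_0,b_1,\dots$ with $\sum b_\alpha^2=1$ near $\{w\ge0\}$. We take $b_0$ supported in $\{w>0\}$, and each other $b_\alpha$ supported in a chart of Proposition~\ref{prop:nf}. Choose cutoffs with values in $[0,1]$ as follows:
\begin{itemize}
\item $\chi_{\rm p}=1$ on $\{w\ge-\delta/2\}$, and $\operatorname{supp}\chi_{\rm p}\subset\{w>-\delta\}$;
\item $\chi_{\rm b}=1$ on $\{w\le-C\delta\}$, and both $\chi_{\rm b}$ and $\chi_{\rm b}\circ\beta^{-1}$ are supported in $\{w<-2\delta\}$.
\end{itemize}
For $|v|\le1$, define
\begin{gather*}
P^1=\Op(\chi_{\rm p}),\qquad P^0=\Op(b_0^2)+\sum_{\alpha\ge1}G_\alpha\sigma G_\alpha^{-1}\Op(b_\alpha^2),\\
P^v=vP^1+(1-v)P^0,\qquad B=S\Op(\chi_{\rm b}),\qquad D=S-B-P^0 .
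\end{gather*}
Thus $P^v$ is the wave that passes the obstacle when a layer of depth about $\delta$ has transparency $v$. The operator $B$ contains the reflections away from tangency, and $D$ the remaining ones.

\begin{lem}\label{lem:cut}
The operators $T$, $B$ and $P^v-1$ have size $1$ along $\cD\cup\cR$, and $D$ has size $\delta^{1/8}$. The operator $P^v$ does not enlarge wave front sets, commutes with pseudodifferential operators up to $o(1)$, and satisfies
\[
\|P^vf\|\le\|P^1f\|+o(1)\|f\|.
\]
\end{lem}

\begin{proof}
Up to $O(h^\infty)$,
\[
D=\sum_{\alpha\ge1}\tilde G_\alpha(m-\sigma)G_\alpha^{-1}\Op(b_\alpha^2)\Op(1-\chi_{\rm b}).
\]
The sizes therefore follow from Proposition~\ref{prop:nf} and Lemma~\ref{lem:mult}. Lemma~\ref{lem:fio} shows that the cutoffs depending on $\delta$ cost only a uniform constant.

The multiplier $\sigma$ varies at the scale $\delta\sqrt h\gg h$. So it does not enlarge wave front sets, and its commutator with a pseudodifferential operator is $O(\sqrt h/\delta)$. Write $G_\alpha$ as a microlocally unitary operator times an elliptic pseudodifferential one. Since $|v+(1-v)\sigma|\le1$, the operator $C_\alpha=G_\alpha(v+(1-v)\sigma)G_\alpha^{-1}$ has microlocally norm at most $1+o(1)$. With $C_0=1$,
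\[
P^v=\sum_\alpha\Op(b_\alpha)^*C_\alpha\Op(b_\alpha)P^1+o(1),
\]
which gives the last inequality.
\end{proof}

\subsection{The field of a wave packet}
The next lemma is needed only for Theorem~\ref{th2}. Call a set of lines in $\cU$ \emph{$K$-converging} if any two of its elements satisfy $Q^-\le-c|\ul z|^2+CK^2h$, with fixed constants $c,C>0$.

\begin{lem}\label{lem:field}
Uniformly for $x$ in a bounded subset of $\R^d\setminus\Theta$, we have $\|E\phi_z(x)\|_X\le Ch^{-n/4}$. For every $K\ge1$, the bound improves to $C_Lh^{-n/4}K^{-L}$ for $z\in\cU$ outside a bounded number of $K$-converging sets, which depend on $x$.
\end{lem}

\begin{proof}
The free field $H\phi_z(x)$ is $O(h^{-n/4})$ and decays rapidly with the distance, measured by $\dd$, from $z$ to the lines through $x$. Let $\rho'\ll\rho$ be small, as required in the second step.

\emph{Step 1: $\dist(x,\Theta)\ge\rho'$.} By \eqref{far},
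\[
E\phi_z(x)=\sum_{z^+}\langle T\phi_z,\phi_{z^+}\rangle\,H\chi\phi_{z^+}(x)+O(h^\infty).
\]
The relevant lines $z^+$ meet $\Theta^{\rho'/2}$ and then pass through $x$. Consider two pairs $(z,z^+)$ of this kind, both in $\cD$ or both in $\cR$. Then $|\ul z^+|\le C|\ul\omega^+|$. So \eqref{flight} and Lemma~\ref{lem:refl} give
\[
0\ge Q^-(z,z')+c\big(|\ul z|^2+|\ul z^+|^2\big).
\]
Errors of size $K\sqrt h$ in the lines add a term $CK^2h$. Thus each $z$ has $O(K^{2n})$ such partners $z^+$, and the lines $z$ that have one form two $K$-converging sets. Summation over dyadic $K$ concludes this case.

\emph{Step 2: $\dist(x,\Theta)<\rho'$.} By \eqref{flight}, the lines through $x$ satisfy $Q^-\le-c|\ul z|^2$. The same is true of any small set whose chords are almost tangent to the family of lines through a boundary point. The $K\sqrt h$-neighborhood of such a set is $K$-converging.

By compactness, it suffices to treat $H_\Theta\phi_z(x)$ for $x$ near $x_0\in\partial\Theta$ and $z$ near a line $z_0$. It is negligible if $x_0\notin z_0$, or if $z_0$ leaves $\Theta$ transversally at $x_0$. If $z_0$ enters transversally at $x_0$, it is the sum of an incident and a reflected WKB wave. These are carried by two smooth families of lines, which tend to the lines through $x_0$ as $x\to x_0$.

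In the tangent case, Proposition~\ref{prop:nf} reduces us to $u[\phi](x)$, where $\phi$ is a packet at a point $(y^0,\eta^0)$ near $(y_0,0)$. Write $\mathcal A=\Ai-(1-m(t_0))A_+$ in \eqref{MT}. By the integral formula for $\Ai$, the first term is an oscillatory integral with the smooth nondegenerate phase $\theta+\xi\zeta+\xi^3/3$. It is therefore $O(h^{-n/4})$, with rapid decay away from
\[
\{(\partial_\eta\theta+\xi\partial_\eta\zeta,\eta):\ \zeta=-\xi^2\}.
\]
At the base point, this manifold is tangent to
\[
\Pi_0=\{\dot\eta_1=0,\ \dot y'=\partial_{\eta'}^2\theta\,\dot\eta'\}.
\]
Its incoming half parametrizes lines through $x_0$. So $\Pi_0$ is the tangent plane to the family of lines through $x_0$.

Consider the second term. After factoring out $h^{-n/4}$, we must bound an average over the window, with a prefactor $\lambda^{1/6}$. We have $\zeta\le\eta_1$, and $\partial_{\eta'}^\alpha\zeta=O(\eta_1-\zeta)$ for $\alpha\neq0$.

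In the region $t_0\ge-1$, the product $A_+(t)(1-m(t_0))$ is bounded and rapidly decreasing in $t_0$. So this region contributes $O(\lambda^{1/6}\lambda^{-2/3}h^{-1/2})=O(1)$.

In the region $t_0\le-1$, we get two integrals with amplitude $|\zeta|^{-1/4}$ times a classical symbol of order zero, and with phases
\[
\Phi_\iota-y^0\cdot\eta,\qquad\Phi_\iota=\theta+\tfrac23|\zeta|^{3/2}-\tfrac43\iota|\eta_1|^{3/2},\qquad\iota=0,1 .
\]
Since $|\zeta|\ge|\eta_1|$ and $\partial_1\zeta$ is close to $1$,
\begin{equation}\label{second}
\partial_1^2\Phi_0\simeq|\zeta|^{-1/2},\qquad-\partial_1^2\Phi_1\simeq|\eta_1|^{-1/2}\ge|\zeta|^{-1/2}.
\end{equation}
Decompose the $\eta_1$ integral into pieces $|\zeta|\simeq4^{-j}$, where $2^{-j}\gtrsim h^{1/3}$. Van der Corput's lemma bounds each piece by $C\sqrt h$. By \eqref{second}, $|\partial_1\Phi_\iota-y_1^0|\ge c2^{-j}$ on all but a bounded number of pieces. The first derivative test bounds each of those by $Ch2^{3j/2}$. The sum is $O(\sqrt h)$, which is the required uniform bound.

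We turn to the decay. The derivatives in $\eta'$ preserve the symbol estimates, and $\partial_{\eta'}\Phi_\iota$ is Lipschitz and independent of $\iota$. So we may integrate by parts in $\eta'$ before applying the above bounds. This gives rapid decay in $|y^{0\prime}-\partial_{\eta'}\Phi_0|/\sqrt h$. The same holds for $t_0\ge-1$, where we drop the term $|\zeta|^{3/2}$ if $\zeta>0$. Introduce the sets
\[
\Gamma_\iota=\{(\partial_\eta\Phi_\iota,\eta):\eta_1<0\},\qquad\Gamma_*=\{\eta_1=0,\ y'=\partial_{\eta'}\Phi_0\}.
\]
Suppose that $(y^0,\eta^0)$ is at distance $K\sqrt h$ from $\Gamma_\iota\cup\Gamma_*$, and that the decay in $y'$ does not already give $K^{-L}$. Then $|\eta_1^0|\ge cK\sqrt h$. If $\eta_1^0>0$, the term is negligible. Otherwise let $\mathsf b=|\partial_1^2\Phi_\iota(\eta^0)|$. By the monotonicity in \eqref{second}, $|\partial_1\Phi_\iota-y_1^0|\ge cK\mathsf b\sqrt h$ on the window. Each integration by parts in $\eta_1$ gains $(K\mathsf b)^{-1}$, and the amplitude is $O(\mathsf b^{1/2})$. So we obtain $K^{-L}$ again.

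Finally, $|\partial_1^2\Phi_\iota|$ is large near the base point, and $\partial_\eta\partial_{\eta'}\Phi_\iota$ is continuous. Hence the chords of each of $\Gamma_0,\Gamma_1,\Gamma_*$ are almost parallel to $\Pi_0$, as required.
\end{proof}

\section{Construction of an approximate resolvent}

We restore the index $j$, writing $R_j$ for $R_{\Theta_j}$. The letters $T,B,D,P^v$ now denote diagonal operators on $L^2(\mathbb S^n)^N$, and $Fg=(F_jg)_j$.

Let $A_j$ be a pseudodifferential cutoff, equal to $1$ near the lines that meet $\Theta_j$ and supported in the interior of $\cU_j$. Then $T_j=A_jT_jA_j$, $P_j^v-1=A_j(P_j^v-1)A_j$, $E_j=E_jA_j$ and $F_j=A_jF_j$, up to $O(h^\infty)$. For $i\ne j$, let $\chi_{ji}$ be as in \eqref{far} for the directions from $\Theta_i^\rho$ to $\Theta_j^\rho$. The operator of free flight is
\[
\sY_{ji}=A_j\chi_{ji}A_i,\qquad\sY_{jj}=0 .
\]

For $g\in L^2(\Omega)$ supported in a fixed ball, we look for $R(\lambda)g$ in the form
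\begin{equation}\label{G}
\mathcal Gg=R_0g+\sum_j(R_j-R_0)g+\sum_jE_jf_j .
\end{equation}
This function is outgoing and solves $(-\Delta-\lambda^2)\mathcal Gg=g$ in $\Omega$. By \eqref{far}, its trace on $\partial\Theta_j$ is
\begin{equation}\label{trace}
H\big(\sY Fg+\sY Tf-f\big)_j+O(h^\infty)\big(\|f\|+\|g\|\big).
\end{equation}

Near a given line, number the obstacles $j$ such that $\cU_j$ contains it, in the order in which they are met. Microlocally, $\sY$ is then strictly triangular. As $P^v$ does not enlarge wave front sets, $(\sY(P^v-1))^N=O(h^\infty)$. So
\[
W_v=\sum_{l<N}\big(\sY(P^v-1)\big)^l
\]
inverts $1-\sY(P^v-1)$ up to $O(h^\infty)$. We set
\[
M_v=W_v\sY B,\qquad M=W_0\sY(B+D).
\]
Since $T=(P^0-1)+B+D$, we have $W_0(1-\sY T)=1-M+O(h^\infty)$. We therefore take in \eqref{G}
\begin{equation}\label{f}
f=\sum_{k<k_h}M^kW_0\sY Fg,\qquad k_h=\lceil A\log(1/h)\rceil .
\end{equation}
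The trace \eqref{trace} is then bounded by $h^{-C}(\|M^{k_h}\|+O(h^\infty))\|g\|$ in $H^{3/2}$.

We also need complex $\lambda$. The operators $\sY$ and $P^0-1$ are oscillatory integrals with bounded phases and with amplitudes that vary slowly in $\lambda$. Cut them off to a slightly larger interval than $I$. Then convolve them in $\lambda$ with a Schwartz function whose Fourier transform has compact support and equals $1$ on a large interval. This changes them by $O(h^\infty)$ on $I$ and makes them entire, with bounds $Ce^{C|\Im\lambda|}$. As $B+D=S-P^0$, it follows that for every $A'$
\begin{equation}\label{hol}
\|M(\lambda)\|+\|W_0(\lambda)\|\le C_{A'}e^{C|\Im\lambda|},\qquad|\Im\lambda|\le A'\log(1/h),
\end{equation}
and that these families are holomorphic in that region.

The next lemma says that a layer of transparency $|v|\le1$ creates no energy.

\begin{lem}\label{lem:L2}
There is $C_0$, independent of $k$ and $\delta$, such that $\|M_v^k\|_{L^2\to L^2}\le C_0$ for $\lambda\in I$, $|v|\le1$ and $h$ small depending on $k$ and $\delta$.
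\end{lem}

\begin{proof}
Let $\Pi_j$ quantize a cutoff with values in $[0,1]$, supported in $\{w_j<-\delta\}$ and equal to $1$ on $\{w_j\le-2\delta\}$. Then $B=\Pi B\Pi+O(h^\infty)$, $\|B\|\le1+o(1)$ and $\|W_v\sY\|\le C$. So it suffices to prove that $\|\Pi W_v\sY\Pi\|\le1+o(1)$.

This operator commutes with scalar pseudodifferential operators up to $o(1)$. Using a quadratic partition of unity, we may work near one line and order the obstacles $1,2,\dots$ along it. If $\|g\|\le1$, the components of $W_v\sY\Pi g$ are $A_le_l$, where
\[
e_1=0,\qquad e_{l+1}=P_l^ve_l+\Pi_lg_l .
\]
The two terms on the right have disjoint wave front sets. So do $P_l^1$ and $\Pi_l$. By Lemma~\ref{lem:cut},
\[
\|e_{l+1}\|^2\le\|P_l^1e_l\|^2+\|g_l\|^2+o(1)\le\|e_l\|^2-\|\Pi_le_l\|^2+\|g_l\|^2+o(1).
\]
Summing over $l$ gives $\sum\|\Pi_le_l\|^2\le\|g\|^2+o(1)$.
\end{proof}

\section{Decay of the iterated reflections}\label{sec:decay}

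Let $\mathcal Z_j$ be the finite set of indices of the packets whose line is in $\cU_j$. Our operators are microlocalized in the interior of the sets $\cU_j$. Up to $O(h^\infty)$, we may thus identify them, and their products of $O(\log(1/h))$ factors, with matrices indexed by these sets.

Let $\cH=\bigoplus_j\ell^2(\mathcal Z_j;L^2(I))$. Call $\Gamma\subset\mathcal Z_j$ a \emph{test set} if $Q_j^-(z,z')\le0$ for all $z,z'\in\Gamma$. Let $\cB\subset\cH$ be the space of $X$-valued sequences with the norm
\[
\|f\|_\cB=\sum_j\ \sup_{\Gamma\subset\mathcal Z_j\text{ test set}}\ \sum_{z\in\Gamma}\|f_j(z)\|_X .
\]
In a $K$-converging set, two lines at distance at least $C'K\sqrt h$ satisfy $Q^-\le0$. Any set of indices splits into $O(K^{2n})$ subsets that are $C'K\sqrt h$-separated. Therefore
\begin{equation}\label{conv}
\sum_{z\in\Gamma}\|f_j(z)\|_X\le CK^{2n}\|f\|_\cB\quad\text{if $\Gamma$ is $K$-converging.}
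\end{equation}

\begin{lem}\label{lem:B}
\emph{(i)} Let $l\ge l_0$, and let $Z^{(1)},\dots,Z^{(l)}$ be among $B,D,P^v-1$, with sizes $\mathsf a_1,\dots,\mathsf a_l$ given by Lemma~\ref{lem:cut}. Then
\[
\|\sY Z^{(l)}\cdots\sY Z^{(1)}\|_{\cB\to\cB}\le C_l\,\mathsf a_1\cdots\mathsf a_l .
\]
\emph{(ii)} For $k\ge l_0$, $\|M_1^k\|_{\cB\to\cB}\le C_1Z_k^\delta$, with $C_1$ independent of $k$.
\end{lem}

\begin{proof}
(i) The entry $(j,i)$ of each factor has the stated size along the links from $i$ to $j$. Expand the matrix product and use that $X$ is an algebra. The entry from $z_0$ to $z_l$ is bounded in $X$ by
\[
C_{l,L}\,\mathsf a_1\cdots\mathsf a_l\sum_{\rm types}\ \sum_{K\ {\rm dyadic}}K^{-L}\,\#\{K\sqrt h\text{-chains of indices from $z_0$ to $z_l$}\}.
\]
Fix a type, a value of $K$ and a test set $\Gamma$. By \eqref{chain}, two chains that end in $\Gamma$ satisfy
\[
Q^-(z_0,z_0')\le-c_l\sum_i|\ul z_i|^2+C_lK^2h .
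\]
So their starting points form a $K$-converging set, with constants depending on $l$. Taking $z_0=z_0'$, we also see that at most $C_lK^{2nl}$ of these chains start at a given point. We conclude by \eqref{conv}, with $L>2n(l+1)$.

(ii) Consider the recursion in the proof of Lemma~\ref{lem:L2} with $v=1$. It shows that $(W_1\sY)_{ji}$ acts on the range of $B_i$ as a pseudodifferential operator. Its principal symbol is at most the product of the $\chi_{\rm p}$ over the obstacles met between $\Theta_i$ and $\Theta_j$.

Hence $M_1^k$ is a sum, over the stories $J$ of length $k$ and the final index $j$, of Fourier integral operators associated with $\beta_J$. Their principal symbols have modulus at most $1$, and they are supported on the rays counted in $Z_k^\delta$. By Lemma~\ref{lem:fio}, each has size $\sup\Lambda^{-1/2}$ along the set of endpoints of chains of type $(J,j)$ with $\varepsilon=\vartheta=0$.

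We repeat the proof of (i) with this single factor, using the last assertion of Proposition~\ref{prop:chain}. The constants in that assertion and in Lemma~\ref{lem:fio} do not depend on $k$ or $J$.
\end{proof}

Let $\cB_\mu=[\cH,\cB]_\mu$ be the complex interpolation space \cite{BL}.

\begin{prop}\label{prop:decay}
Assume \eqref{P}. One can fix $\mu\in(0,1)$, $k_1$, $\delta$ and $K_0$ so that, for $h$ small,
\begin{equation}\label{decay}
\|M^kW_0\|_{\cB_\mu\to\cB_\mu}\le Ce^{-ck},\qquad k_1\le k\le k_h .
\end{equation}
Moreover, for each $\lambda\in I$,
\begin{equation}\label{decayL2}
\|M(\lambda)^k\|_{L^2\to L^2}\le Ch^{-C}e^{-ck},\qquad0\le k\le k_h .
\end{equation}
The constants do not depend on the number $A$ in \eqref{f}.
\end{prop}

\begin{proof}
\emph{The transparent layer.} By \eqref{P}, fix $k_0\ge l_0$ with $C_1Z_{k_0}\le1/8$. Lemmas~\ref{lem:Z} and~\ref{lem:B}(ii) give $\|M_1^{k_0}\|_{\cB\to\cB}\le1/4$ for all small $\delta$.

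The operator $M_v^{k_0}$ is a polynomial in $v$ of degree at most $Nk_0$. By Lemma~\ref{lem:B}(i), it is bounded on $\cB$ for $|v|\le1$, uniformly in $\delta$. Hence there is an arc $\mathcal I$ of the unit circle, centered at $1$ and \emph{independent of $\delta$}, such that
\[
\|M_v^{k_0}\|_{\cB\to\cB}\le1/2,\qquad v\in\mathcal I .
\]

\emph{The opaque layer.} Let $\mu=|\mathcal I|/2\pi$. There is a conformal map $s\mapsto v(s)$ from the strip $0<\Re s<1$ onto the unit disc that sends the line $\Re s=1$ to $\mathcal I$ and the point $\mu$ to $0$.

Consider the bounded analytic family $M_{v(s)}^{lk_0}$. On $\Re s=0$ its norm on $\cH$ is at most $2C_0$, by Lemma~\ref{lem:L2}. On $\Re s=1$ its norm on $\cB$ is at most $2^{-l}$. It is a polynomial in $v(s)$ whose coefficients are bounded on both spaces, so Stein's interpolation theorem applies:
\[
\|M_0^{lk_0}\|_{\cB_\mu\to\cB_\mu}\le(2C_0)^{1-\mu}2^{-l\mu}.
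\]
Fix $l$ so that this is at most $1/4$, and set $k_1=lk_0$. Neither $\mu$ nor $k_1$ depends on $\delta$.

\emph{The almost tangent reflections.} The difference $M^{k_1}-M_0^{k_1}$ is a finite sum of products that contain a factor $D$. Its norm is at most $C(k_1)$ on $\cH$, and at most $C(k_1)\delta^{1/8}$ on $\cB$ by Lemma~\ref{lem:B}(i). So its norm on $\cB_\mu$ is at most $C(k_1)\delta^{\mu/8}$. We now fix $\delta$ so that this is at most $1/4$, and then we fix $K_0$. We obtain
\[
\|M^{k_1}\|_{\cB_\mu\to\cB_\mu}\le1/2 .
\]
For $k_1\le k<2k_1$, the operator $M^kW_0$ is bounded on $\cH$ and on $\cB$. This gives \eqref{decay}.

The same proof applies at a fixed $\lambda$, with $\mathbb C$ in place of both $X$ and $L^2(I)$. There are $O(h^{-n})$ indices, so the norms of $\cH$, $\cB$ and $\cB_\mu$ are then equivalent up to powers of $h$. This gives \eqref{decayL2}.
\end{proof}

\section{Proof of the main results}

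\subsection*{The resolvent}
By \eqref{hol}, $\|M(\lambda)^k\|\le C^k$ for $|\Im\lambda|\le1$. Combine this with \eqref{decayL2} by the two constants theorem. We find $\alpha_0>0$ such that
\[
\|M(\lambda)^k\|\le Ch^{-C}e^{-ck/2},\qquad k\le k_h,\quad h\Re\lambda\in[\tfrac13,3],\quad|\Im\lambda|\le2\alpha_0 .
\]
So the operator $\mathcal G$ given by \eqref{G} and \eqref{f} is holomorphic in this region. It is locally bounded by $h^{-C}$, with $C$ independent of $A$.

Given $L$, its trace on $\partial\Omega$ is $O(h^L)$ for real $\lambda$, if $A$ is large. By the two constants theorem again, and after increasing $A$, the same holds for $|\Im\lambda|\le\alpha_0$ and $h\Re\lambda\in[\frac12,2]$.

Subtract from $\mathcal G$ a compactly supported lifting of this trace. We obtain a family $\mathcal G'$ that satisfies the Dirichlet condition, with $(-\Delta-\lambda^2)\mathcal G'=1+\mathcal K$. Here $\mathcal K=O(h^{L-2})$ acts on the functions supported in a fixed large ball. For $\Im\lambda>0$, $\mathcal G'$ takes values in $L^2$, so $R(\lambda)=\mathcal G'(1+\mathcal K)^{-1}$ on these functions. This formula continues $R(\lambda)$ to the strip with a polynomial bound. Since $L$ is arbitrary, it also shows that $\chi(R-\mathcal G)\chi=O(h^L)$ when $A$ is large.

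On the line $\Im\lambda=1/\log(1/h)$, the spectral theorem gives $\|R(\lambda)\|\le Ch\log(1/h)$. The three lines theorem between this line and $\Im\lambda=-\alpha_0$, in the localized form of \cite[Lemma 4.7]{Bur04}, gives the same bound on the real axis. Theorem~\ref{th1} is proved.

\subsection*{A dispersive estimate}
Let $\psi\in C_c^\infty((\frac12,2))$ be real and let $\chi\in C_c^\infty(\R^d)$. We treat both equations at once by setting
\[
U(t)=e^{-it\varphi(\sqrt{-\Delta})}\psi(h\sqrt{-\Delta}).
\]
For the Schr\"odinger equation, $\varphi(\lambda)=h\lambda^2$ and $\mathsf d=d/2$. For the wave equation, $\varphi(\lambda)=\lambda$ and $\mathsf d=(d+1)/2$.

\begin{prop}\label{prop:disp}
There are $r_1>2$ and $t_0$ such that, for $2<r<r_1$, all $L$ and $|t|\ge t_0$,
\[
\|\chi U(t)\chi\|_{L^{r'}\to L^r}\le C_L\,h^{-\mathsf d(1-2/r)}|t|^{-L}.
\]
\end{prop}

\begin{proof}
By duality we may take $t>0$. Stone's formula reads
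\[
\chi U(t)\chi=\frac1{\pi i}\int e^{-it\varphi(\lambda)}\psi(h\lambda)\,\chi\big(R(\lambda)-R(-\lambda)\big)\chi\,\lambda\,d\lambda .
\]
We shift the contour downwards, using an almost analytic extension of $\psi$ and the bound $|e^{-it\varphi}|\le e^{-ct|\Im\lambda|}$.

Shifting to $\Im\lambda=-\alpha_0$ bounds the norm on $L^2$ by $Ch^{-C}e^{-ct}+C_Lh^Lt^{-L}$. The Gaussian heat kernel bound gives $\|U(t)\|_{L^1\to L^\infty}\le Ch^{-d}$. By interpolation, the claim holds for $t\ge C_L\log(1/h)$.

For smaller $t$, replace $R(\lambda)$ by $\mathcal G$ and shift to $\Im\lambda=-A'\log(1/h)$, with $A'$ large. If $t_0$ is large, the terms $R(-\lambda)$, $R_0$ and $R_j$ contribute $O(h^\infty)$ on $L^2$. By \eqref{hol}, so do the terms of \eqref{f} with $k\le ct$, for a small $c>0$. Thus, up to $O(h^L)$ on $L^2$, the operator $\chi U(t)\chi$ equals
\[
\mathcal K(t)=\sum_{ct<k<k_h}\mathcal O_t\,M^kW_0\,\mathcal S,
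\]
where
\[
\mathcal Sg=\lambda\sY F\chi g,\qquad\mathcal O_tf=\frac\chi{\pi i}\int e^{-it\varphi}\psi(h\lambda)\sum_jE_jf_j\,d\lambda .
\]
The operators $H$ and $H_{\Theta_j}$ give spectral representations of the corresponding Laplacians. Together with \eqref{recip}, this shows that $\mathcal O_t:\cH\to L^2$ and $\mathcal S:L^2\to\cH$ are uniformly bounded.

We claim that, for $t\ge1$,
\begin{equation}\label{ends}
\|\mathcal S\|_{L^1\to\cB}\le Ch^{-n/4},\qquad\|\mathcal O_t\|_{\cB\to L^\infty}\le Ch^{n/4-\mathsf d}.
\end{equation}
Reversing lines exchanges $Q^-$ and $-Q^+$. So by \eqref{recip} and Lemma~\ref{lem:field}, the coefficients of $\lambda F_i\delta_x$ are $O(h^{-n/4})$, and they are $O(h^{-n/4}K^{-L})$ outside a bounded number of sets on which $Q_i^+\ge c|\ul z|^2-CK^2h$. On the support of $\sY_{ji}$ we have $Q_j^-\ge Q_i^+$, by \eqref{flight}. Such a set therefore meets a test set in $O(K^{2n})$ points. This gives the first bound.

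For the second, Lemma~\ref{lem:field} and \eqref{conv} give $\|E_jf_j(x)\|_X\le Ch^{-n/4}\|f\|_\cB$. It remains to check that
\[
\Big|\int e^{-it\varphi}\psi(h\lambda)e(\lambda)\,d\lambda\Big|\le Ch^{n/2-\mathsf d}\|e\|_X .
\]
For the wave equation $n/2-\mathsf d=-1$, and this is trivial. For the Schr\"odinger equation $n/2-\mathsf d=-1/2$. Take one term $e^{i\lambda s}e_i$ of a decomposition of $e$, and let $\lambda_*=s/(2th)$. The region $|\lambda-\lambda_*|\le h^{-1/2}$ contributes $O(h^{-1/2})$. Outside it, two integrations by parts gain a factor $C(h|\lambda-\lambda_*|^2)^{-1}$. This proves \eqref{ends}.

Define $r_1$ by $1-2/r_1=\mu$. We interpolate the bounds on $\mathcal S$ and $\mathcal O_t$, and use \eqref{decay}:
\[
\|\mathcal K(t)\|_{L^{r_1'}\to L^{r_1}}\le Ch^{-\mathsf d\mu}e^{-ct}.
\]
The difference $\chi U(t)\chi-\mathcal K(t)$ is $O(h^L)$ on $L^2$ and $O(h^{-d})$ from $L^{r_1'}$ to $L^{r_1}$. In particular, $\mathcal K(t)$ is bounded on $L^2$. Interpolating both operators between the exponents $2$ and $r_1$ concludes the proof.
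\end{proof}

\subsection*{Strichartz estimates near the obstacles}
From now on $d\ge3$. Call $(q,r)$ \emph{sharp} if $q>2$ and the admissibility condition of Theorem~\ref{th2} is an equality. For such pairs,
\begin{equation}\label{unit}
\|U(t)f\|_{L^q([0,1],L^r)}\le Ch^{-\mathsf d(\frac12-\frac1r)}\|f\|_{L^2}.
\end{equation}
For the wave equation, this follows from the local estimates of Smith and Sogge \cite{SS95} on manifolds with strictly concave boundary, and from finite speed of propagation.

For the Schr\"odinger equation, Ivanovici \cite{Iva} proved the global estimates outside one strictly convex obstacle. Take a partition of unity $(\chi_j)$ such that $\chi_j=1$ near $\Theta_j$. Then $\chi_jU(t)f$ solves the equation outside $\Theta_j$ alone, with a source $h[\Delta,\chi_j]U(t)f$ that is bounded in $L^\infty_tL^2$. Duhamel's formula gives \eqref{unit}.

Let $V_l=1_{[l,l+1]}(t)\chi U(t)$. By \eqref{unit}, $V_lV_{l'}^*:L^{q'}L^{r'}\to L^qL^r$ has norm $O(h^{-\mathsf d(1-2/r)})$ for every sharp pair. For $r$ close to $2$, Proposition~\ref{prop:disp} adds a factor $\langle l-l'\rangle^{-L}$ for every $L$. By interpolation along the sharp line, a factor $\langle l-l'\rangle^{-2}$ is gained for every sharp pair with $q<\infty$. Young's inequality and the $TT^*$ argument give
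\begin{equation}\label{near}
\|\chi U(t)f\|_{L^q(\R,L^r)}\le Ch^{-\mathsf d(\frac12-\frac1r)}\|f\|_{L^2}.
\end{equation}

\subsection*{Conclusion for the Schr\"odinger equation}
Let $\chi_0$ be a cutoff equal to $1$ near the obstacles. The generalized plane waves of $\Omega$ are
\[
H_\Omega=(1-\chi_0)H-R(\lambda)[\Delta,\chi_0]H .
\]
We claim that
\begin{equation}\label{planew}
\|\chi_1H_\Omega(\lambda)\|_{L^2(\mathbb S^n)\to L^2}\le C\min(1,\lambda^{n/2}).
\end{equation}
For bounded $\lambda>0$ this holds for every cutoff $\chi_1$, because the cut-off resolvent is bounded there when $d\ge3$ \cite{Bur98}.

For large $\lambda$, we take $\chi_1$ supported outside a large ball. The scattered part of $H_\Omega f$ is then $R_0g$, where $g$ is supported in a smaller ball and $\|g\|\le\lambda^C\|f\|$ by Theorem~\ref{th1}. Its far field has norm at most $2\|f\|$, by the unitarity of the scattering matrix of $\Omega$. So \eqref{planew} follows from \eqref{far}.

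By Plancherel's theorem in time, \eqref{planew} gives the smoothing estimate
\[
\|\chi_1e^{it\Delta}u_0\|_{L^2(\R,H^{1/2})}\lesssim\|u_0\|_{L^2}
\]
without loss, for $\chi_1$ supported outside a large ball.

The rest follows Staffilani and Tataru \cite{ST}. Let $u_0$ have frequencies in one dyadic block, and let $\chi=1$ on that large ball. At high frequency, $\chi u$ is bounded in $L^qL^r$ by \eqref{near} and a rescaling of time. At bounded frequency, \eqref{planew} and elliptic regularity bound $\chi u$ in $L^2H^k\cap L^\infty H^k$ for every $k$, hence in $L^qL^r$.

The function $(1-\chi)u$ solves the free equation with the compactly supported source $[\Delta,\chi]u$, which is bounded in $L^2H^{-1/2}$. The free smoothing and Strichartz estimates, with the lemma of Christ and Kiselev \cite{CK}, bound it in $L^qL^r$ since $q>2$. Finally we sum the blocks by the Littlewood--Paley inequality for the Dirichlet Laplacian \cite{IP}.

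\section{The wave equation}

It suffices to treat $u=e^{-it\sqrt{-\Delta}}f$, where $f$ has frequencies comparable to some $\Lambda>0$. By Bernstein's inequality, which follows from the heat kernel bound, we may assume that $(q,r)$ is sharp. Then $s=\frac{d+1}{(d-1)q}\in[0,1)$, and we must prove that $\|u\|_{L^qL^r}\lesssim\Lambda^s\|f\|_{L^2}$.

For large $\Lambda$, \eqref{near} bounds $\chi u$. For bounded $\Lambda$, \eqref{planew} and Hardy's inequality bound $\chi u$ by $C\Lambda\|f\|_{L^2}$ in $L^2H^k\cap L^\infty H^k$, since $n\ge2$. This is enough because $s<1$.

The function $\tilde u=(1-\chi)u$ solves the free wave equation with source $[\Delta,\chi]u$. For $s=0$ and $s=1$, Hardy's inequality and \eqref{planew} give, with the Sobolev norms of $\R^d$,
\[
\|\tilde u(0)\|_{\dot H^s}+\|\partial_t\tilde u(0)\|_{\dot H^{s-1}}+\|[\Delta,\chi]u\|_{L^2(\R,\dot H^{s-1})}\lesssim\Lambda^s\|f\|_{L^2}.
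\]
By interpolation the same holds for $0\le s\le1$. Since $1-s\le(d-1)/2$, we have the free local energy estimate $\|\chi e^{it|D|}g\|_{L^2H^{1-s}}\lesssim\|g\|_{\dot H^{1-s}}$ of \cite{SS00}. Its dual, the free Strichartz estimate and the lemma of Christ and Kiselev give $\|\tilde u\|_{L^qL^r}\lesssim\Lambda^s\|f\|_{L^2}$.

Summing the dyadic blocks completes the proof of Theorem~\ref{th2}. \qed

\end{document}
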